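# Polyhedral Banach spaces have the weak fixed point property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Banach space isomorphic to a polyhedral space has the weak fixed point property for nonexpansive maps. It follows that a Lindenstrauss space has this property if and only if it contains no isometric copy of $C[0,1]$. In particular every predual of $\ell_1$ has it, and $C(\Omega)$ has it exactly when the compact space $\Omega$ is scattered. The last statement was open even for $C(\omega^\omega+1)$ with the supremum norm. We also prove that a C\*-algebra has the property if and only if it is scattered, and that asymptotically uniformly smooth spaces and spaces of nontrivial type have it. All the positive results hold for every equivalent norm.

## 1. Introduction

Banach spaces are real, and C\*-algebras are regarded as real Banach spaces. A space has the *weak fixed point property* (w-FPP) if every nonexpansive self-map of a nonempty weakly compact convex subset has a fixed point. A space is *polyhedral* if the unit balls of its finite-dimensional subspaces are polytopes. It is a *Lindenstrauss space* if its dual is isometric to an $L_1$-space.

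Casini, Miglierina and Piasecki [6] proved that a Lindenstrauss space is polyhedral if and only if it contains no isometric copy of $c$. That work belongs to a programme relating the geometry of Lindenstrauss spaces to fixed points, which led to a characterization of the weak\* fixed point property for duals of separable Lindenstrauss spaces [7, 8]. We solve the fixed point problem for the Lindenstrauss spaces themselves, and for all polyhedral spaces.

### Known results

- Alspach [1] showed that $L_1[0,1]$ fails the w-FPP. Hence so does every space containing $C[0,1]$ isometrically.
- Maurey [17] proved the w-FPP for $c_0$, and Borwein and Sims [4] for $c$.
- Elton, Lin, Odell and Szarek [10] proved it in 1983 for $C(\Omega)$ with $\Omega$ compact metrizable of finite Cantor–Bendixson height. Infinite height remained open. Domínguez Benavides and Japón Pineda [9] state this problem and treat certain subspaces.
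- A 2026 preprint of OpenAI [19] proves the fixed point property for all reflexive spaces. A note of Tanaka, quoted in [3, §6], extends the w-FPP to spaces with the Radon–Nikodým property.
- In December 2026 Barroso [3] proved the w-FPP for every equivalent norm on $c_0$. He also covers spaces in which weakly null sequences have subsequences with slowly growing sums, such as $c_0(\ell_p)$ for $(3+\sqrt5)/2<p<\infty$.

These results do not reach $C(\omega^\omega+1)$. That space fails the Radon–Nikodým property, and it contains Schreier's weakly null sequence, whose sums grow linearly along every subsequence.

### New results

A C\*-algebra is *scattered* if each of its self-adjoint elements has countable spectrum.

**Theorem A.** *A Banach space has the w-FPP if each of its separable closed subspaces is isomorphic to a subspace of one of the following:*

*(a) a polyhedral Banach space;*

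*(b) a scattered C\*-algebra;*

*(c) an asymptotically uniformly smooth space;*

*(d) a space of Rademacher type $p>1$.*

**Theorem B.** *For a Lindenstrauss space $X$ the following are equivalent.*

1. *$X$ has the w-FPP.*
2. *Every Banach space isomorphic to a subspace of $X$ has the w-FPP.*
3. *$X$ contains no isometric copy of $C[0,1]$.*
4. *$X$ contains no isomorphic copy of $\ell_1$.*
5. *$X$ is Asplund, that is, its separable subspaces have separable duals.*
6. *Every separable closed subspace of $X$ is isomorphic to a polyhedral space.*

*In particular, for compact Hausdorff $\Omega$, the space $C(\Omega)$ has the w-FPP if and only if $\Omega$ is scattered.*

**Theorem C.** *A C\*-algebra has the w-FPP if and only if it is scattered.*

The necessity of these conditions comes from Alspach's example and classical structure theory. Their sufficiency is new. We do not decide whether every Asplund space has the w-FPP.

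### Method

Section 2 shows that every nonexpansive self-map of a bounded closed convex set has a *Lipschitz* family of approximate fixed points, indexed by the infinite simplex. After this the map plays no further role. The task is to find a norm-convergent sequence far out in such a family.

Section 3 gives an induction principle for doing so. Its main step, Lemma 2, turns approximate convergence into exact convergence by adjoining $\omega_1$ vertices to the simplex. This permits transfinite induction without accumulation of errors.

Compositions of resolvents, and the displacement estimate for them, are used in [19] and [3], and the estimate goes back to Bruck [5]. Trees of iterated weak limits come from the concentration argument of Kalton and Randrianarivony [14]. We use none of the positive fixed point theorems listed above.

## 2. A Lipschitz simplex of approximate fixed points

Let $\mathbb N=\{0,1,\dots\}$. For a set $I$, let $\Delta(I)$ be the set of finitely supported probability vectors on $I$ with **rational** entries. It carries the $\ell_1$ metric and has vertices $e_i$. If $I\subset J$, we regard $\Delta(I)$ as a subset of $\Delta(J)$. Put
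$$\Delta=\Delta(\mathbb N),\qquad \Delta_n=\Delta(\{n,n+1,\dots\}).$$
A sequence $(\mu_j)$ is *escaping* if $\mu_j\in\Delta_j$ for every $j$.

**Proposition 1.** *Let $C$ be a nonempty bounded closed convex subset of a Banach space, and let $T:C\to C$ be nonexpansive. There is a Lipschitz map $\sigma:\Delta\to C$ such that*
$$\lim_{n\to\infty}\ \sup_{\mu\in\Delta_n}\|T\sigma(\mu)-\sigma(\mu)\|=0 .$$

*Proof.* After translating and scaling, $0\in C$ and $\operatorname{diam}C\le1$. Put $d(x)=\|Tx-x\|$, a 2-Lipschitz function. Choose $t_n\in(0,1]$ with
$$t_n\Big(1+\sum_{j<n}t_j^{-1}\Big)\le 2^{-n}.$$
By the contraction principle, for $x\in C$ there is a unique $R_nx\in C$ with
$$R_nx=t_nx+(1-t_n)TR_nx.$$
Subtracting two such equations shows that $R_n$ is nonexpansive. Moreover,
$$d(R_nx)\le t_n,\qquad \|R_nx-x\|\le d(x)/t_n. \tag{1}$$
The first bound follows from $R_nx-TR_nx=t_n(x-TR_nx)$. The second follows from $\|R_nx-x\|\le(1-t_n)(\|R_nx-x\|+d(x))$.

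For $\mu\in\Delta$ put $s_j=\sum_{i\ge j}\mu(i)$ and $r_j=s_{j+1}/s_j$, with $r_j=0$ when $s_j=0$. In all cases $r_js_j=s_{j+1}$. Define
$$b_j=R_j(r_j^2\,b_{j+1}),\qquad \sigma(\mu)=b_0 .$$
For large $j$ we have $r_j=0$, and the formula reads $b_j=R_j0$. It determines the remaining $b_j\in C$ by downward recursion.

Let $\mu'\in\Delta$ have data $s_j',r_j',b_j'$. Since all points of $C$ have norm at most 1,
$$\begin{aligned}\|b_j-b_j'\|&\le|r_j^2-r_j'^2|+\min(r_j,r_j')^2\|b_{j+1}-b_{j+1}'\|\\&\le2|r_j-r_j'|+r_jr_j'\|b_{j+1}-b_{j+1}'\|.\end{aligned}$$
Put $D_j=s_js_j'\|b_j-b_j'\|$ and multiply by $s_js'_j$. This gives
$$\begin{aligned}D_j-D_{j+1}&\le2|s_{j+1}s_j'-s_js_{j+1}'|=2|\mu'(j)s_j-\mu(j)s_j'|\\&\le2|\mu(j)-\mu'(j)|+2\mu(j)\|\mu-\mu'\|_1 .\end{aligned}$$
Since $D_j=0$ for large $j$, summation yields
$$\|\sigma(\mu)-\sigma(\mu')\|=D_0\le4\|\mu-\mu'\|_1.$$

Now let $\mu\in\Delta_n$. Then $r_j=1$ for $j<n$, so $\sigma(\mu)=R_0\cdots R_{n-1}b_n$. Also $d(b_n)\le t_n$. For nonexpansive $F$ we have $\|FGb-b\|\le\|Gb-b\|+\|Fb-b\|$. Hence (1) gives
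$$\|\sigma(\mu)-b_n\|\le\sum_{j<n}\|R_jb_n-b_n\|\le t_n\sum_{j<n}t_j^{-1}\le2^{-n}.$$
Thus $d(\sigma(\mu))\le3\cdot2^{-n}$. ∎

Consider the following property of a Banach space $X$.

> **(S)** For every Lipschitz map $\sigma:\Delta\to X$ with relatively weakly compact range, there is an escaping sequence $(\mu_j)$ such that $(\sigma(\mu_j))$ converges in norm.

Property (S) implies the w-FPP: for the map of Proposition 1, the limit is a fixed point. Property (S) is invariant under isomorphisms and passes to closed subspaces. Since $\Delta$ is countable, a space has (S) whenever all its separable closed subspaces do.

The classes (a), (c) and (d) are closed under passing to closed subspaces, and (b) is closed under passing to C\*-subalgebras. **To prove Theorem A, it therefore suffices to prove (S) for separable spaces in these four classes.**

## 3. An induction principle

Fix a nonempty weakly compact subset $K$ of a separable Banach space, and a metric $d_w\le1$ inducing its weak topology.

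A *test* is a bounded pseudometric $p$ on $K$ such that $\|x_j-x\|\to0$ implies $p(x_j,x)\to0$. For a countable family $\mathcal P$ of tests, $(x_j)$ is *$\mathcal P$-convergent* to $x$ if $x_j\to x$ weakly and $p(x_j,x)\to0$ for every $p\in\mathcal P$. A *system* is a countable family $(\sigma_k)_{k\ge1}$ of 1-Lipschitz maps $\Delta\to K$.

- $\mathcal P$ is **attainable** if for every system there is an escaping sequence $(\mu_j)$ such that $(\sigma_k(\mu_j))_j$ is $\mathcal P$-convergent for each $k$.
- $\mathcal P$ is **almost attainable** if for every finite $\mathcal F\subset\mathcal P$, every $\varepsilon>0$ and every system, there is an escaping sequence $(\mu_j)$ such that each $(\sigma_k(\mu_j))_j$ has a weak limit $z_k$ and
$$\limsup_j p(\sigma_k(\mu_j),z_k)\le\varepsilon\qquad(k\ge1,\ p\in\mathcal F).$$

The empty family is attainable, by a diagonal argument. Subfamilies of attainable families are attainable. To prove (S) for a separable space, it suffices to show that the single test $\|x-y\|$ is attainable on every $K$. Indeed, we can rescale $\sigma$ and take $K$ to be the weak closure of its range.

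### Adding a vertex

Let $I$ be countable, let $\sigma_k:\Delta(I)\to K$ $(k\ge1)$ be 1-Lipschitz, and let $\theta:\mathbb N\to I$ be injective. For $\mu\in\Delta$ write $\theta\mu=\sum_i\mu(i)e_{\theta(i)}$. The *sections along $\theta$* are the maps
$$\mu\longmapsto\sigma_k\big((1-t)\nu+t\,\theta\mu\big),\qquad k\ge1,\quad \nu\in\Delta(I),\quad t\in\mathbb Q\cap[0,1].$$
There are countably many, so they form a system.

Suppose that all sections converge weakly along an escaping sequence $(\mu_j)$. Take a new index $v\notin I$. For $\eta\in\Delta(I\cup\{v\})$ define
$$\eta^{[j]}=\eta+\eta(v)(\theta\mu_j-e_v)\in\Delta(I),\qquad \sigma_k(\eta)=\text{weak-}\lim_j\sigma_k(\eta^{[j]}). \tag{2}$$
The limit exists because $\sigma_k(\eta^{[j]})$ is the value of a fixed section at $\mu_j$.

If $\eta(v)=0$ then $\eta^{[j]}=\eta$, so (2) extends $\sigma_k$. The map $\eta\mapsto\eta^{[j]}$ is the restriction of a linear map sending vertices to probability vectors, so it does not increase $\ell_1$ distances. By weak lower semicontinuity of the norm, the extension is again 1-Lipschitz. We call this *adding the vertex $v$ along $\theta$ and $(\mu_j)$*.

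### From approximate to exact convergence

**Lemma 2.** *Every almost attainable family is attainable.*

*Proof.* Write $\mathcal P=\{p_1,p_2,\dots\}$, with repetitions allowed. Rescaling the tests, assume $p_i\le1$. Fix a system $(\sigma_k)$.

Let $Z=\prod_{k\ge1}K$ carry the product of the weak topologies. It is compact and metrizable, and closures and limits in $Z$ refer to this topology. We also use the metric
$$\rho(z,z')=\sum_{k\ge1}2^{-k}\Big(d_w(z_k,z_k')+\sum_{i\ge1}2^{-i}p_i(z_k,z_k')\Big).$$
Put $S=(\sigma_k):\Delta\to Z$ and
$$\delta(z)=\inf\{2^{-n}+\rho(z,S(\mu)):\ n\in\mathbb N,\ \mu\in\Delta_n\}.$$
The function $\delta$ is 1-Lipschitz for $\rho$. If $\delta(z)=0$, there is an escaping sequence with $\rho(S(\mu_j),z)\to0$, which is what we need. So we look for a zero of $\delta$.

**Step 1: extension to $\Delta(\omega_1)$.** Write each countable ordinal as $\xi=\lambda+n$, where $\lambda$ is zero or a limit ordinal and $n\in\mathbb N$. Put
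$$\kappa(\xi)=2^{-n},\qquad W(\eta)=\sum_{\xi\in\operatorname{supp}\eta}\kappa(\xi).$$
For each countable limit ordinal $\lambda>0$, fix a strictly increasing cofinal map $\theta_\lambda:\mathbb N\to\lambda$ with $\kappa(\theta_\lambda(i))\le2^{-i}$. Such a map exists because adding an integer to an ordinal below $\lambda$ keeps it below $\lambda$. Note that
$$W(\theta_\lambda\mu)\le2^{1-j}\qquad(\mu\in\Delta_j). \tag{3}$$

We extend $S$ recursively to $\Delta(\omega_1)$, so that its coordinates remain 1-Lipschitz and
$$\delta(S(\eta))\le W(\eta). \tag{4}$$
The function $\delta$ is not changed. On $\Delta=\Delta(\omega)$, inequality (4) follows by taking $n=\min\operatorname{supp}\eta$ in the definition of $\delta$. At limit stages we take unions.

Suppose $S$ is defined on $\Delta(\xi)$, where $\xi=\lambda+n\ge\omega$. Apply almost attainability to the sections along $\theta_\lambda$, with $\mathcal F=\{p_1,\dots,p_{n+1}\}$ and $\varepsilon=2^{-n-1}$. Add the vertex $\xi$ along $\theta_\lambda$ and the resulting sequence. If $\max\operatorname{supp}\eta=\xi$, then
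$$S(\eta^{[j]})\to S(\eta),\qquad \limsup_j\rho\big(S(\eta^{[j]}),S(\eta)\big)\le2^{-n}. \tag{5}$$
The vertex $\xi$ is absent from the support of $\eta^{[j]}$, so (3) gives
$$W(\eta^{[j]})\le W(\eta)-2^{-n}+2^{1-j}.$$
Since (4) holds for $\eta^{[j]}$, we get $\delta(S(\eta))\le2^{-n}+\limsup_jW(\eta^{[j]})\le W(\eta)$. This completes the recursion.

**Step 2: a compact set on which $\delta$ is densely small.** Let $\Lambda_\alpha$ be the closure of $S\big(\Delta([\alpha,\omega_1))\big)$. These nonempty compact sets decrease. Since $Z$ is second countable, they are eventually constant. Fix $\alpha<\omega_1$ with
$$\Lambda_\alpha=\Lambda_{\alpha+\omega}=:\Lambda.$$
Given $\varepsilon>0$, let $E$ be the closure of $\{z\in\Lambda:\delta(z)<\varepsilon\}$. We show that $E=\Lambda$.

For $\eta\in\Delta([\alpha,\omega_1))$, let $W_0(\eta)$ be the sum of $\kappa$ over $\operatorname{supp}\eta\cap[\alpha,\alpha+\omega)$. We prove, by induction on $\xi=\max\operatorname{supp}\eta$, that
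$$W_0(\eta)<\varepsilon\ \Longrightarrow\ S(\eta)\in E. \tag{6}$$
If $\xi<\alpha+\omega$, then $W_0(\eta)=W(\eta)$ and $S(\eta)\in\Lambda$, so (4) applies.

Otherwise $\xi=\lambda+n$ with $\lambda\ge\alpha+\omega$. For large $j$ we have $\theta_\lambda(j)\ge\alpha$, and hence $\eta^{[j]}\in\Delta([\alpha,\xi))$. By (3), we also have $W_0(\eta^{[j]})\le W_0(\eta)+2^{1-j}<\varepsilon$ for large $j$. The induction hypothesis gives $S(\eta^{[j]})\in E$, and (5) gives $S(\eta)\in E$. This proves (6).

Since $W_0$ vanishes on $\Delta([\alpha+\omega,\omega_1))$, it follows that $\Lambda=\Lambda_{\alpha+\omega}\subset E$.

**Step 3: a point of continuity.** There is $z\in\Lambda$ at which every coordinate map $\Lambda\to(K,\|\cdot\|)$ is continuous. Here is the standard argument. Fix $k$ and $r>0$. By norm separability, $\Lambda$ is covered by countably many closed sets of the form $\{z:\|z_k-a\|\le r\}$. By Baire's theorem, the union of their interiors in $\Lambda$ is dense. Any point in the intersection of these dense open sets, over all $k$ and all rational $r>0$, will do.

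By Step 2 there are $z^j\in\Lambda$ with $z^j\to z$ and $\delta(z^j)\to0$. Each coordinate of $z^j$ converges in norm, so $\rho(z^j,z)\to0$. Hence $\delta(z)=0$. ∎

### Trees and flat tests

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For functions of $s=(j_1,\dots,j_m)\in\mathbb N^m$, write
$$\operatorname{Lim}_s=\lim_{j_1\to\mathcal U}\cdots\lim_{j_m\to\mathcal U}.$$
This is the limit along an ultrafilter on $\mathbb N^m$ that contains all the sets $\{s:\min s\ge n\}$.

Let $\mathcal Q$ be a countable family of tests. A *$\mathcal Q$-tree of height $m$* is a family $(x_s)$ in $K$, indexed by the sequences in $\mathbb N$ of length at most $m$, such that for $|s|<m$:

- $(x_{s,j})_j$ is $\mathcal Q$-convergent to $x_s$;
- $\|x_{s,j}-x_s\|\le2/m$ for every $j$.

A test $p$ is **flat over $\mathcal Q$** if there are numbers $\varepsilon_m\to0$ such that
$$\operatorname{Lim}_s\,p(x_s,x_\emptyset)\le\varepsilon_m$$
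for every $\mathcal Q$-tree of height $m$. By the triangle inequality along a branch, this limit is zero when $p\in\mathcal Q$ or $p=d_w$.

**Proposition 3.**

*(i) The union of an increasing sequence of attainable families is attainable.*

*(ii) If $\mathcal Q$ is attainable and $\mathcal P$ is a countable family of tests that are flat over $\mathcal Q$, then $\mathcal Q\cup\mathcal P$ is attainable.*

*Proof.* By Lemma 2 it suffices to prove almost attainability. For (i) this is immediate, since every finite subfamily lies in one member of the sequence.

For (ii), fix a finite $\mathcal F\subset\mathcal Q\cup\mathcal P$, a number $\varepsilon>0$ and a system $(\sigma_k)$. Choose $m$ so that $\operatorname{Lim}_sp(x_s,x_\emptyset)<\varepsilon$ for all $p\in\mathcal F$ and all $\mathcal Q$-trees of height $m$.

Add vertices $v_m,v_{m-1},\dots,v_1$, in this order. Each time, take $\theta$ to be the inclusion of $\mathbb N$. When adding $v_i$, use an escaping sequence $(\mu^i_j)_j$ along which all the current sections are $\mathcal Q$-convergent. For $s=(j_1,\dots,j_i)$ put
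$$\eta_s=\frac1m\big(\mu^1_{j_1}+\dots+\mu^i_{j_i}+e_{v_{i+1}}+\dots+e_{v_m}\big).$$
If $i<m$, then $\eta_{s,j}=\eta_s^{[j]}$, in the notation of the step at which $v_{i+1}$ was added. Also $\|\eta_{s,j}-\eta_s\|_1=2/m$. Hence $(\sigma_k(\eta_s))_s$ is a $\mathcal Q$-tree of height $m$ for every $k$. Call its root $z_k$.

For each $n$, the finite intersection property of the ultrafilter gives $s\in\mathbb N^m$ with $\min s\ge n$ such that
$$d_w(\sigma_k(\eta_s),z_k)<2^{-n},\qquad p(\sigma_k(\eta_s),z_k)<\varepsilon\qquad(k\le n,\ p\in\mathcal F).$$
Put $\mu_n=\eta_s\in\Delta_n$. This is the required escaping sequence. ∎

Part (i) handles the limit stages of any induction over a countable ordinal.

## 4. Polyhedral spaces

**Lemma 4.** *Let $h:K\to\mathbb R$ be 1-Lipschitz for the norm. Suppose that $K$ is a countable union of weakly closed sets, on each of which the restriction of $h$ is weakly continuous. If $\mathcal Q$ is attainable, then it remains attainable after adjoining the test $|h(x)-h(y)|$.*

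*Proof.* Topological terms refer to the weak topology. By Baire's theorem, every nonempty closed subset of $K$ has a nonempty relatively open subset $V$ such that $h|_V$ is continuous.

Put $K_0=K$. If $K_\alpha\ne\emptyset$, choose such a subset $V_\alpha\subset K_\alpha$ and put $K_{\alpha+1}=K_\alpha\setminus V_\alpha$. At limit ordinals take intersections. By second countability, $K_\gamma=\emptyset$ for some countable $\gamma$.

For $\alpha<\gamma$ choose a continuous function $\chi_\alpha:K\to[0,1]$ whose zero set is $K_{\alpha+1}$. Define
$$p_\alpha(x,y)=|\chi_\alpha(x)h(x)-\chi_\alpha(y)h(y)|,$$
and for $\alpha\le\gamma$ put $\mathcal Q_\alpha=\mathcal Q\cup\{p_\beta:\beta<\alpha\}$. If $x\notin K_\alpha$, then $\chi_\beta(x)>0$ for some $\beta<\alpha$. Therefore:
$$\text{if $(x_j)$ is $\mathcal Q_\alpha$-convergent to $x\notin K_\alpha$, then } h(x_j)\to h(x). \tag{7}$$

We show that $p_\alpha$ is flat over $\mathcal Q_\alpha$. Proposition 3 and transfinite induction then show that $\mathcal Q_\gamma$ is attainable, and (7) with $\alpha=\gamma$ proves the lemma.

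Take a $\mathcal Q_\alpha$-tree of height $m$. Define $H(s)=h(x_s)$ for $|s|=m$, and $H(s)=\lim_{j\to\mathcal U}H(s,j)$ for $|s|<m$. We claim that
$$x_s\notin K_\alpha\ \Longrightarrow\ H(s)=h(x_s), \tag{8}$$
$$x_s\in V_\alpha\ \Longrightarrow\ |H(s)-h(x_s)|\le2/m. \tag{9}$$
Both hold when $|s|=m$, and we argue by downward induction on $|s|$.

If $x_s\notin K_\alpha$, then $x_{s,j}\notin K_\alpha$ for large $j$. So (8) follows from (7) and the induction hypothesis.

If $x_s\in V_\alpha$, then $x_{s,j}\notin K_{\alpha+1}$ for large $j$. Hence one of two cases holds for $\mathcal U$-almost all $j$.

- *$x_{s,j}\in V_\alpha$.* Continuity of $h|_{V_\alpha}$ gives $\lim_{j\to\mathcal U}h(x_{s,j})=h(x_s)$. Passing to the limit in (9) for the nodes $(s,j)$ gives (9) for $s$.
- *$x_{s,j}\notin K_\alpha$.* By (8), $H(s,j)=h(x_{s,j})$. This is within $2/m$ of $h(x_s)$, because $h$ is 1-Lipschitz.

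This proves the claim. Since $\operatorname{Lim}_s\chi_\alpha(x_s)=\chi_\alpha(x_\emptyset)$, we have
$$\operatorname{Lim}_s\,p_\alpha(x_s,x_\emptyset)=\chi_\alpha(x_\emptyset)\,|H(\emptyset)-h(x_\emptyset)|.$$
This vanishes if $x_\emptyset\in K_{\alpha+1}$. Otherwise it is at most $2/m$, by (8) and (9). ∎

A *boundary* for $X$ is a set $B\subset B_{X^*}$ such that each $x\in X$ satisfies $f(x)=\|x\|$ for some $f\in B$. We use two theorems of Fonf (see [11, §6]). A separable polyhedral Banach space has a countable boundary. Conversely, a Banach space with a countable boundary is isomorphic to a polyhedral space.

**Proof of Theorem A(a).** Let $X$ be separable with a countable boundary $\{f_n\}$, and let $K\subset X$ be weakly compact. For $a\in K$ put $h_a(x)=\|x-a\|$. The sets
$$F_n=\{x\in K:\|x-a\|\le f_n(x-a)\}$$
are weakly closed and cover $K$. On $F_n$ we have $h_a(x)=f_n(x-a)$. So Lemma 4 applies to $h_a$.

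Let $(a_i)$ be norm dense in $K$. By Lemma 4 and Proposition 3(i), the family of all the tests $|h_{a_i}(x)-h_{a_i}(y)|$ is attainable. If $x_j$ converges to $x$ for this family, then
$$\limsup_j\|x_j-x\|\le2\|x-a_i\|\qquad\text{for every }i.$$
Thus $x_j\to x$ in norm, and $X$ has (S). ∎

## 5. Scattered C\*-algebras

We use the structure theorem of Jensen and Huruya (see [12]). A scattered C\*-algebra $A$ has an increasing chain of closed ideals $(I_\alpha)_{\alpha\le\gamma}$ with $I_0=0$ and $I_\gamma=A$, such that:

- at a limit ordinal, $I_\alpha$ is the closure of the union of its predecessors;
- each $I_{\alpha+1}/I_\alpha$ is isomorphic to the algebra $\mathcal K(H_\alpha)$ of compact operators on a nonzero Hilbert space.

If $A$ is separable, then $\gamma$ is countable.

**Proof of Theorem A(b).** Let $A$ be separable and scattered, and let $K\subset A$ be weakly compact. For $a\in A$ put $p_a(x,y)=\|a(x-y)\|$. Choose a countable dense subset $B_\beta$ of the unit ball of $I_{\beta+1}$, and let
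$$\mathcal Q_\alpha=\{p_a:\ a\in B_\beta,\ \beta<\alpha\}.$$
Since $K$ is bounded, $\mathcal Q_\alpha$-convergence of $x_j$ to $x$ implies
$$\|c(x_j-x)\|\to0\qquad(c\in I_\alpha). \tag{10}$$

For a tree of height $m$ and $s=(j_1,\dots,j_m)$, write
$$y_i=x_{(j_1,\dots,j_i)}-x_{(j_1,\dots,j_{i-1})}.$$
Then $x_s-x_\emptyset=\sum_iy_i$ and $\|y_i\|\le2/m$. The vector $y_i$ depends only on $j_1,\dots,j_i$, and it tends weakly to zero as $j_i\to\infty$.

We use the following consequence of the C\*-identity. Let $u_1,\dots,u_m$ be elements of a C\*-algebra, depending on $s$, of norm at most $2/m$. Suppose that $\operatorname{Lim}_s\|u_i^*u_l\|=0$ for all $i<l$, or that $\operatorname{Lim}_s\|u_lu_i^*\|=0$ for all $i<l$. Expanding $u^*u$ or $uu^*$ for $u=\sum_iu_i$ gives
$$\operatorname{Lim}_s\Big\|\sum_iu_i\Big\|^2\le\frac4m. \tag{11}$$

We prove by induction that every $\mathcal Q_\alpha$ is attainable. Only the successor step needs an argument. Assume that $\mathcal Q_\alpha$ is attainable, and let $q:A\to A/I_\alpha$ be the quotient map. For $a\in B_\alpha$ put $\bar p_a(x,y)=\|q(a(x-y))\|$.

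*The tests $\bar p_a$ are flat over $\mathcal Q_\alpha$.* For $b,c\in I_{\alpha+1}$, the operator $x\mapsto q(b)q(x)q(c)$ on $A$ is compact. Indeed, replacing $q(b)$ and $q(c)$ by finite-rank elements of the ideal $\mathcal K(H_\alpha)$ gives finite-rank operators approximating it in norm. Hence for $i<l$, with the earlier indices fixed,
$$\|q(ay_l)\,q(ay_i)^*\|\to0\qquad(j_l\to\infty).$$
Now apply (11) with $u_i=q(ay_i)$. By Proposition 3, the family $\mathcal Q'=\mathcal Q_\alpha\cup\{\bar p_a:a\in B_\alpha\}$ is attainable.

*The tests $p_a$, $a\in B_\alpha$, are flat over $\mathcal Q'$.* Take a $\mathcal Q'$-tree and $i<l$. By (10),
$$\limsup_{j_l\to\infty}\|(ay_i)^*ay_l\|\le\frac2m\operatorname{dist}\big((ay_i)^*a,\,I_\alpha\big)\le\frac2m\|q(ay_i)\|.$$
The right side tends to zero as $j_i\to\infty$, because $\bar p_a\in\mathcal Q'$. Now apply (11) with $u_i=ay_i$. By Proposition 3, $\mathcal Q_{\alpha+1}$ is attainable, which completes the induction.

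Finally, in a $\mathcal Q_\gamma$-tree, (10) gives $\|y_i^*y_l\|\to0$ as $j_l\to\infty$, for $i<l$. By (11), the test $\|x-y\|$ is flat over $\mathcal Q_\gamma$. It is therefore attainable, and $A$ has (S). ∎

## 6. Asymptotic uniform smoothness and type

In both proofs $X$ is separable and $K\subset X$ is weakly compact.

**Proof of Theorem A(c).** We use the following standard consequence of asymptotic uniform smoothness. For every $\varepsilon>0$ there is $\tau>0$ such that
$$\limsup_j\|x+y_j\|\le\|x\|+\varepsilon t$$
whenever $(y_j)$ is weakly null and $\|y_j\|\le t\le\tau\|x\|$.

Take $m$ with $2/m\le\tau\varepsilon$, and a $\emptyset$-tree of height $m$. Separating the cases $\|x_s-x_\emptyset\|\ge\varepsilon$ and $\|x_s-x_\emptyset\|<\varepsilon$, we get
$$\limsup_j\|x_{s,j}-x_\emptyset\|\le\max\Big\{\|x_s-x_\emptyset\|+\frac{2\varepsilon}m,\ \varepsilon+\frac2m\Big\}.$$
Iteration gives $\operatorname{Lim}_s\|x_s-x_\emptyset\|\le3\varepsilon+2/m$. This is the argument of [14]. The test $\|x-y\|$ is thus flat over $\emptyset$, and it is attainable by Proposition 3. ∎

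**Proof of Theorem A(d).** We first prove an inequality in the spirit of [2]. Let $F:\mathbb N^a\to K$ and $G:\mathbb N^b\to K$, and let $\bar G$ be the weak limit $\operatorname{Lim}_tG(t)$. Let $\operatorname{Lim}^*$ be any iterated $\mathcal U$-limit in the $a+b$ variables of $(s,t)$ that preserves the order within $s$ and the order within $t$. Then
$$\operatorname{Lim}_s\|F(s)-\bar G\|\le\operatorname{Lim}^*\|F(s)-G(t)\|. \tag{12}$$

We induct on $a+b$, the case $a+b=0$ being trivial. Fix the outermost variable, apply the induction hypothesis, and take the limit in that variable. If the variable belongs to $s$, this gives (12) directly. If it belongs to $t$, we also use that $y\mapsto\operatorname{Lim}_s\|F(s)-y\|$ is convex and continuous, hence weakly lower semicontinuous.

Let $X$ have type $p>1$. By Ivanisvili, van Handel and Volberg [13], $X$ has Enflo type $p$. In particular there is $M$ with the following property. If $g:\{-1,1\}^m\to X$ changes by at most $r$ in norm when one coordinate changes, then the average of $\|g(\zeta)-g(-\zeta)\|$ is at most $Mm^{1/p}r$.

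Let $(\sigma_k)$ be a system. For $s=(j_1,\dots,j_m)$ put
$$\eta_s=\frac1m\sum_ie_{j_i},\qquad F_k(s)=\sigma_k(\eta_s).$$
Given indices $j_i^{\pm1}$, apply the preceding inequality to $g(\zeta)=F_k(j_1^{\zeta_1},\dots,j_m^{\zeta_m})$, with $r=2/m$. Take iterated limits in the order $j_1^{1},j_1^{-1},\dots,j_m^{1},j_m^{-1}$, outermost first. Applying (12) for each $\zeta$ gives
$$\operatorname{Lim}_s\|F_k(s)-\bar F_k\|\le2Mm^{1/p-1}\qquad(k\ge1).$$
The right side tends to zero and does not depend on $k$. Selecting $\mu_n=\eta_s$ as at the end of the proof of Proposition 3 shows that the test $\|x-y\|$ is almost attainable. By Lemma 2 it is attainable. ∎

## 7. The two characterizations

**Proof of Theorem B.** We use three classical facts (see [15] and [16, Theorem 2.3]).

- Every separable subspace of a Lindenstrauss space lies in a separable Lindenstrauss subspace $Y$.
- If $Y^*$ is nonseparable, then $Y$ contains an isometric copy of $C(\{0,1\}^{\mathbb N})$, and hence of every separable Banach space.
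- If $Y^*$ is separable, then it is isometric to $\ell_1$ or to some $\ell_1^n$.

The implication (2)⇒(1) is trivial. The implication (1)⇒(3) follows from Alspach's example, since $L_1[0,1]$ embeds isometrically in $C[0,1]$. The first two facts give (3)⇒(5), and (5)⇒(4)⇒(3) is clear.

Assume (5). By the third fact, the dual ball of each separable Lindenstrauss subspace $Y$ has countably many extreme points. They form a boundary, so $Y$ is isomorphic to a polyhedral space by Fonf's theorem. With the first fact, this gives (6). Theorem A(a) gives (6)⇒(2).

Finally, $C(\Omega)$ is a Lindenstrauss space, and it is Asplund exactly when $\Omega$ is scattered [18]. ∎

**Proof of Theorem C.** Sufficiency is Theorem A(b). If $A$ is not scattered, choose a self-adjoint $a\in A$ with uncountable spectrum, and a Cantor set $P\subset\operatorname{sp}(a)\setminus\{0\}$.

Extend each real $f\in C(P)$ to a continuous function $\tilde f$ on $\mathbb R$ as follows. Set $\tilde f(0)=0$. Make $\tilde f$ affine on the bounded components of $\mathbb R\setminus(P\cup\{0\})$ and constant on the two unbounded ones. Then $f\mapsto\tilde f(a)$ is a linear isometry of $C(P)$ into $A$. Hence $A$ contains $L_1[0,1]$ isometrically and fails the w-FPP by [1]. ∎
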